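\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Res}{\mathrm{Res}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\ini}{\mathrm{in}}
\newcommand{\spr}{\mathrm{sp}}\newcommand{\rig}{\mathrm{rig}}\newcommand{\WD}{\mathrm{WD}}
\newcommand{\SR}{\mathscr R}\newcommand{\SD}{\mathscr D}\newcommand{\SX}{\mathscr X}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

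\begin{document}
\title{The radius of analyticity of unitary representations of $\GL_2(\Q_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be an absolutely irreducible $2$-dimensional $p$-adic representation of $G_{\Q_p}$, and let $\Pi(V)$ be the associated Banach representation of $\GL_2(\Q_p)$. The locally analytic vectors of $\Pi(V)$ are filtered by their radius of analyticity. For $p>2$, we prove that this filtration begins exactly at the radius of overconvergence of the $(\varphi,\Gamma)$-module of $V$. This is a $p$-adic form of the preservation of depth. When $V$ is de Rham, we express the common radius through the highest ramification break of its Weil--Deligne representation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a finite extension of $\Q_p$, and let $V$ be an absolutely irreducible $2$-dimensional $L$-representation of $G_{\Q_p}$. Under the $p$-adic local Langlands correspondence \cite{Co10b,CDP}, $V$ is matched with an irreducible unitary Banach representation $\Pi(V)$ of $\GL_2(\Q_p)$. One of the basic properties of the classical correspondence is that it preserves depth \cite{MP,ABPS}: the ramification of the parameter tells how small a congruence subgroup must be in order to fix a vector. In general $\Pi(V)$ has no smooth vectors and $V$ is infinitely ramified. However, $\Pi(V)$ always has locally analytic vectors \cite{ST}, and $V$ is always overconvergent \cite{CC}. Each of these two properties is measured by a radius.

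Assume $p>2$. Let $g_1,\dots,g_4$ be topological generators of $K=1+pM_2(\Z_p)$, and put $b^{\mathbf n}=\prod_i(g_i-1)^{n_i}$ for $\mathbf n\in\mathbb N^4$. For $\Pi=\Pi(V)$ and $1/p<\sigma<1$, set
\[
\Pi_\sigma=\Big\{v\in\Pi\ :\ \sup_{\mathbf n}\sigma^{-|\mathbf n|}\|b^{\mathbf n}v\|<\infty\Big\}.
\]
The $b^{\mathbf n}v$ are the Mahler coefficients of the orbit map of $v$. By Amice's theorem the union of the $\Pi_\sigma$ is the space of locally analytic vectors, and the smaller $\sigma$ is, the larger are the polydiscs on which the orbit maps converge. We call
\[
\rho(\Pi)=\inf\{\sigma\in(1/p,1):\Pi_\sigma\ne0\}
\]
the \emph{radius of analyticity} of $\Pi$. Colmez \cite{Co10b} discovered that locally analytic vectors come from overconvergent elements of the $(\varphi,\Gamma)$-module. Colmez and Dospinescu \cite{CD} described the steps of the filtration by radius in these terms, for radii sufficiently close to $1$. Their work leaves open where the filtration starts.

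\begin{ques}\label{q}
For which $\sigma$ is $\Pi(V)_\sigma$ nonzero, in terms of $V$?
\end{ques}

To state the answer, let $\Delta$ be a $(\varphi,\Gamma)$-module over the Robba ring, and let $\gamma\in\Gamma$ have cyclotomic character $1+p$. We define the \emph{radius of overconvergence} $\rho(\Delta)$ as the least $\rho\ge1/p$ with the following property: $\Delta$ extends as a $(\varphi,\Gamma)$-module to the annulus $\rho<|T|<1$, and on each circle $|T|=\sigma$ of this annulus with $\sigma\in p^\Q$, the spectral radius of $\gamma-1$ is less than $\sigma$. Some condition on $\gamma$ is needed, because modules of rank $1$ extend to every annulus. We prove the following.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Let $p>2$. For every absolutely irreducible $V$ of dimension $2$,
\[
\rho(\Pi(V))=\rho(\mathrm D_\rig(V)).
\]
This number $\rho$ lies in $p^\Q$. For $1/p<\sigma<1$, the space $\Pi(V)_\sigma$ is zero if $\sigma<\rho$ and infinite dimensional if $\sigma\geq\rho$.
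\end{thm}

For de Rham representations, the radius recovers the classical depth. Let $\Psi$ be the Herbrand function of $\Q_p(\mu_{p^\infty})/\Q_p$. Thus $\Psi(m)=p^m-1$ for $m\in\mathbb N$, and $\Psi$ is affine between consecutive integers. Put
\[
f(r)=p^{-\frac{p}{(p-1)(1+\Psi(r))}}.
\]

\begin{thm}[Theorem \ref{thm:dR}]\label{thm:B}
Suppose moreover that $V$ is de Rham. Let $r\ge 0$ be the highest ramification break, in the upper numbering, of its Weil--Deligne representation. Then $\rho(\Pi(V))=\max(1/p,f(r))$.
\end{thm}

In particular, the most analytic vectors of $\Pi(V)$ need not include any locally algebraic one (Example \ref{ex}).

For trianguline $V$, the locally analytic vectors were determined by Colmez \cite{Co14} and, in the non-exceptional case, by Liu, Xie and Zhang \cite{LXZ}. They are built from principal series, which makes Question \ref{q} accessible by direct computation. Ray \cite{Ray} produced rigid analytic vectors for crystalline $V$. For other $V$, we know of no earlier lower bound for $\rho(\Pi(V))$ beyond those imposed by the central and infinitesimal characters. On the Galois side, bounds for radii of overconvergence appear in \cite{Gao} and \cite{RJ}. The closest relative of Theorem \ref{thm:B} is Colmez's formula \cite{Co08} for the Artin conductor in terms of the convergence of de Rham periods.

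Here is an outline of the proof of Theorem \ref{thm:A}. Let $M$ be the dual of $\Pi$, suitably twisted. We complete $M$ at the radius $\sigma$ and reduce modulo a uniformizer. The result is a module over a polynomial ring, whose support
\[
S_\sigma\subset M_2(\overline\F_p)
\]
is stable under conjugation by $\GL_2(\F_p)$. Poincar\'e duality for $K$ shows that $S_\sigma$ is empty or infinite. A Gr\"obner basis argument shows that at the critical radius it is nonempty and misses $0$, like the orbit of an unrefined minimal $K$-type \cite{MP}.

The link with $\Delta=\mathrm D_\rig(V)$ is Proposition \ref{prop:circle}. Using Colmez's sheaf on $\mathrm P^1$, we show that after inverting $\mat1p01-1$, the completion of $M$ is generated by images of the sections of $\Delta$ over one circle. If $\rho(\Pi)>\rho(\Delta)$, this confines the critical support to finitely many lines through $0$, which is absurd. If $\rho(\Pi)<\rho(\Delta)$, it gives a quotient of a generic fibre of $\Delta$ on which $\gamma-1$ is small. We pass from the quotient to the kernel by duality, as is done for triangulations in \cite{LXZ}. We then extend $\Delta$ to a larger annulus by a variant of the Frobenius antecedents of Christol and Dwork \cite{ChD}.

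Section 2 contains the results on $(\varphi,\Gamma)$-modules, and \S3 collects what we use from the correspondence. The supports $S_\sigma$ are studied in \S4. Theorem \ref{thm:A} is proved in \S5, and the radius is computed for trianguline and de Rham representations in \S6. We do not treat $p=2$, radii $\sigma\le1/p$, or congruence subgroups attached to points of the tree other than vertices.

\section*{Notation and conventions}

The prime $p$ is odd. We write $\OO,\varpi,k$ for the ring of integers, a uniformizer and the residue field of $L$. We normalize $|x|=p^{-v(x)}$ by $v(p)=1$, and put $\omega=p^{-1/(p-1)}$. A radius is \emph{rational} if it belongs to $p^\Q$. The spectral radius of a bounded operator $u$ on a Banach space $E$ is $\spr(u|E)=\lim\|u^n\|^{1/n}$.

Let $\SR$ be the Robba ring over $L$, and let $t=\log(1+T)$. We identify $\Gamma$ with $\Z_p^\times$, so that $\varphi(1+T)=(1+T)^p$ and $\gamma(1+T)=(1+T)^{1+p}$. For a character $\eta$ of $\Q_p^\times$, the module $\SR(\eta)$ has a basis on which $\varphi$ acts by $\eta(p)$ and $\Gamma$ acts by $\eta$. In $G=\GL_2(\Q_p)$ we put
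\[
\alpha=\mat p001,\quad h=\mat1101,\quad g_1=h^p,\quad g_2=\mat{1+p}001,\quad g_3=\mat10p1,\quad g_4=\mat{1+p}00{1+p}.
\]
We write $b_i=g_i-1$ and $b=b_1$, and we also denote $g_2$ by $\gamma$.

\section{Preliminaries on $(\varphi,\Gamma)$-modules}

\subsection{Models over annuli}

In this section $I$ denotes a closed subinterval of $(1/p,1)$ with rational endpoints, and $\sigma$ denotes a rational radius in $(1/p,1)$. Let $B_I$ be the ring of analytic functions on the annulus $|T|\in I$. It is a principal ideal domain. Put $B_\sigma=B_{[\sigma,\sigma]}$, and let $F_\sigma$ be the completion of its fraction field for the Gauss norm $|\cdot|_\sigma$. As $\omega^p<1/p$, the map $\varphi$ makes $B_{I^{1/p}}$ a free $B_I$-module with basis $(1+T)^i$, $0\le i<p$. The same holds for $F_{\sigma^{1/p}}$ over $F_\sigma$.

Let $\Delta$ be a $(\varphi,\Gamma)$-module over $\SR$. For $1/p\le\rho<1$, let $\A_\rho$ be the annulus $\rho<|T|<1$. A \emph{model of radius $\rho$} of $\Delta$ is a vector bundle $\mathcal M$ on $\A_\rho$ with a continuous semilinear action of $\Gamma$ and an equivariant isomorphism $\varphi^*\mathcal M\cong\mathcal M|_{\A_{\rho^{1/p}}}$, whose germ at $|T|=1$ is $\Delta$. Models exist when $\rho$ is close to $1$. We write $\Delta_I$ and $\Delta_\sigma$ for the modules of sections of a model.

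If $I^{1/p}\subset(\rho,1)$, we let $E_I$ be $\Delta_{I^{1/p}}$, regarded as a $B_I$-module through $\varphi$. If moreover $I\subset(\rho,1)$, then
\begin{equation}\label{eq:dec}
E_I=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi(\Delta_I).
\end{equation}
As usual, $\psi:E_I\to\Delta_I$ is defined by requiring $\varphi\psi$ to be the projection onto the summand $i=0$.

\begin{lem}\label{lem:unique}
A morphism of $(\varphi,\Gamma)$-modules extends uniquely to any models of the same radius $\rho$. In particular a model of radius $\rho$ is unique if it exists.
\end{lem}
\begin{proof}
The morphism is a $\varphi$-invariant section $x$ of the Hom bundle over some $\A_\tau$. Then $\psi(x)$ extends $x$ to $\A_{\max(\tau^p,\rho)}$, and we iterate. Uniqueness and equivariance follow by analytic continuation.
\end{proof}

A model of radius $\rho$ is \emph{good} if $\spr(\gamma-1|\Delta_\sigma)<\sigma$ for all rational $\sigma\in(\rho,1)$. Thus $\rho(\Delta)$ is the infimum of the radii of good models; we check below that these exist. By Lemma \ref{lem:unique} good models glue, so the infimum is attained. By the same lemma and Galois descent, it does not change when $L$ is enlarged.

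\subsection{Spectral estimates}

We have $\gamma(T)=T+(1+T)\varphi(T)$. Hence the norm of $\gamma-1$ on $B_\sigma$ and on $F_\sigma$ is at most
\[
\mu(\sigma):=\max(\sigma^{p-1},1/p)<\sigma .
\]
A \emph{$\gamma$-module} over $B_\sigma$ or $F_\sigma$ is a finite free module $E$ with a semilinear bijection $\gamma$. We put
\[
\lambda(E)=\max\big(\mu(\sigma),\spr(\gamma-1|E)\big).
\]

\begin{lem}\label{lem:norm}
\begin{enumerate}
\item[(i)] If $\lambda>\lambda(E)$, the topology of $E$ is defined by a norm with $\|ax\|\le|a|_\sigma\|x\|$ for all scalars $a$ and $\|\gamma-1\|\le\lambda$.
\item[(ii)] For a $\gamma$-module $E$ over $B_\sigma$, we have $\lambda(F_\sigma\otimes E)=\lambda(E)$.
\item[(iii)] Let $\lambda<1$. The $\gamma$-modules over $F_\sigma$ with $\lambda(E)\le\lambda$ are stable under subquotients, extensions, tensor products and $\Hom$.
\end{enumerate}
\end{lem}
\begin{proof}
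Start from the norm given by a basis. We have the Leibniz rule
\begin{equation}\label{eq:leibniz}
(\gamma-1)^n(ax)=\sum_j\binom nj\,\gamma^{n-j}(\gamma-1)^j(a)\cdot(\gamma-1)^{n-j}(x).
\end{equation}
It shows that the norm $\sup_n\lambda^{-n}\|(\gamma-1)^nx\|$ satisfies (i). It also shows that $\lambda(E)$ is determined by the growth of $(\gamma-1)^n$ on the basis, which gives (ii).

In a short exact sequence, the spectral radius of the middle term is the maximum of the other two. For tensor products and $\Hom$, use norms as in (i) with $\|\gamma-1\|<1$. Then $\gamma$ is an isometry, and (iii) follows from the identities $\gamma\otimes\gamma-1=(\gamma-1)\otimes\gamma+1\otimes(\gamma-1)$ and $\gamma u\gamma^{-1}-u=((\gamma-1)u-u(\gamma-1))\gamma^{-1}$.
\end{proof}

By an \emph{operator} on a vector bundle $\mathcal M$ over $\A_\rho$, we mean a family of bounded $L$-linear endomorphisms of the $\mathcal M_I$ which is compatible with restriction.

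\begin{lem}\label{lem:convex}
Let $u$ be an operator on $\mathcal M$. Then $\log\spr(u|\mathcal M_\sigma)$ is a convex function of $\log\sigma$, and $\spr(u|\mathcal M_I)$ is at most the larger of the spectral radii at the endpoints of $I$. In particular, if $\spr(u|\mathcal M_\sigma)\le\sigma^a$ for some fixed $a$ and all $\sigma\in(\rho,1)$, and if the inequality is strict for one $\sigma$, then it is strict for all.
\end{lem}
\begin{proof}
Choose a basis $(e_l)$ of $\mathcal M_I$. For $\sigma\in I$, the norm of $u^n$ on $\mathcal M_\sigma$ is $\sup_{m,l}\sigma^{-m}|u^n(T^me_l)|_\sigma$. Each term is log-convex in $\log\sigma$, so the spectral radius is too. The norm of $\mathcal M_I$ is the maximum of the norms at the two endpoints, which gives the second claim. Finally, a convex function which is $\le0$ on an open interval and negative at one point is negative throughout.
\end{proof}

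Let $\theta$ be the operator $\varphi(T)^{-1}(\gamma-1)$ on the modules $E_I$.

\begin{lem}\label{lem:theta}
Suppose that $\Delta$ has a model of radius less than $\sigma$. Then $\lambda(E_\sigma)\le\max(\sigma,\lambda(\Delta_\sigma))$, and $\theta$ preserves the summands of \eqref{eq:dec}. If $\lambda(\Delta_\sigma)<\sigma$, then on the $i$-th summand:
\begin{enumerate}
\item[(i)] $\spr(\theta-i)<1$, and hence $\spr(\theta^p-\theta)<1$;
\item[(ii)] if $i\neq0$, then $\gamma-1$ is invertible and $\spr((\gamma-1)^{-1})\le\sigma^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Identify the $i$-th summand with $\Delta_\sigma$. Then $\varphi(T)$ becomes $T$, and $\gamma-1$ becomes
\[
(1+T)^i\gamma-1=\big((1+T)^i-1\big)+(1+T)^i(\gamma-1).
\]
Use a norm as in Lemma \ref{lem:norm}(i). The first claim is then clear. If $\lambda(\Delta_\sigma)<\lambda<\sigma$, we get $\|\theta-i\|\le\max(\sigma,\lambda/\sigma)<1$, which implies (i) and (ii).
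\end{proof}

We can now see that good models exist. Take any model, and a rational radius $\tau$ in its range. By continuity, $\gamma^{p^n}\to1$ in operator norm on each $\Delta_\sigma$, so $\spr(\gamma-1|\Delta_\sigma)<1$. By convexity these spectral radii are at most some $\lambda_0<1$ on $[\tau,\tau^{1/p}]$. Lemma \ref{lem:theta} and induction give $\spr(\gamma-1|\Delta_\sigma)\le\max(\sigma^p,\lambda_0)$ for all $\sigma\ge\tau$. So the model is good on $\A_{\max(\tau,\lambda_0)}$.

\subsection{Extension of models}

In this subsection $\Delta$ has a model of radius $\rho$, and $\rho'$ satisfies
\begin{equation}\label{eq:rho'}
1/p\le\rho'<\rho\le\rho'^{\,1/p}.
\end{equation}
The $E_I$ then form a vector bundle $E$ on $\A_{\rho'}$.

\begin{lem}\label{lem:extend}
Let $u$ be an operator on $E$ such that $\spr(u^p-u|E_\sigma)<1$ for all $\sigma\in(\rho',1)$. Suppose that for $\sigma>\rho$ it preserves the summands of \eqref{eq:dec}, with $\spr(u-i)<1$ on the $i$-th. Then $\Delta$ has a model of radius $\rho'$. For all $\sigma>\rho'$, the operator $u$ preserves $\varphi(\Delta_\sigma)$ and has spectral radius less than $1$ on it.
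\end{lem}
\begin{proof}
By Lemma \ref{lem:convex}, $\spr(u^p-u|E_I)<1$. So the action of $\Z_p[X]$ on $E_I$ through $u$ extends continuously to the $(p,X^p-X)$-adic completion, which is $\prod_{i=0}^{p-1}\Z_p[[X-i]]$. The idempotent of the factor $i=0$ defines an operator $P$ on $E$. On its image $u$ has spectral radius less than $1$.

For $\sigma>\rho$ we have $P=\varphi\psi$ on $E_\sigma$. If $I$ contains such a $\sigma$, then $E_I\to E_\sigma$ is injective. Therefore $P$ is $B_I$-linear on $E_I$ and commutes with $\Gamma$, and the $(1+T)^iP(1+T)^{-i}$ are orthogonal idempotents with sum $1$. Such intervals exhaust $(\rho',1)$. Hence $PE$ is a $\Gamma$-equivariant bundle on $\A_{\rho'}$ whose pullback by $\varphi$ is the given model on $\A_{\rho'^{1/p}}$. Over $\A_\rho$, the map $\varphi$ identifies the given model with $PE$. So $PE$ is a model of radius $\rho'$.
\end{proof}

\begin{prop}\label{prop:criterion}
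Suppose that the model of radius $\rho$ is good, and that $\lambda(F_\sigma\otimes E_\sigma)\le\sigma$ for all rational $\sigma\in(\rho',1)$. Then $\rho(\Delta)\le\rho'$.
\end{prop}
\begin{proof}
For any $\lambda>\sigma$, Lemma \ref{lem:norm} gives a norm on $E_\sigma$ with $\|\theta\|\le\lambda/\sigma$. So $\spr(\theta^p-\theta|E_\sigma)\le1$ for all $\sigma>\rho'$. The inequality is strict for $\sigma>\rho$ by Lemma \ref{lem:theta}, hence everywhere by Lemma \ref{lem:convex}. Lemma \ref{lem:extend} now provides a model of radius $\rho'$.

Since $\varphi$ embeds $\Delta_\sigma$ in $E_\sigma$ as a direct summand, $\spr(\gamma-1|\Delta_\sigma)\le\sigma$ for all $\sigma>\rho'$. This is strict for $\sigma>\rho$, so the new model is good by Lemma \ref{lem:convex}.
\end{proof}

\section{$p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}

\subsection{Colmez's sheaf}

From now on $V$ is absolutely irreducible of dimension $2$, $\Pi=\Pi(V)$ and $\Delta=\mathrm D_\rig(V)$. Let $D$ be Fontaine's \'etale $(\varphi,\Gamma)$-module of $V$, and let $D^\dagger=\bigcup_rD^{(0,r]}$ be its overconvergent part. For small $r>0$, the module $D^{(0,r]}$ is stable under $\Gamma$ and free of rank $2$ over the Banach algebra of bounded analytic functions on $p^{-r}\le|T|<1$. A basis of it is a basis of $\Delta$. Write $\det\Delta=\SR(\nu)$, and let $\delta$ be the central character of $\Pi$. Then
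\begin{equation}\label{eq:central}
\nu(1+p)=(1+p)\,\delta(1+p).
\end{equation}

The next theorem is due to Colmez. For (i)--(iii) see \cite[Ch.~II, V]{Co10b} and \cite{CD}, and for the irreducibility see also \cite{CDP}. For (iv) see \cite[\S II.2]{Co10a}: the intersection is the module $D^{\mathrm{nr}}$, which vanishes because $V$ is absolutely irreducible of dimension $2$.

\begin{thm}\label{thm:colmez}
There is a $G$-equivariant sheaf $U\mapsto D\boxtimes U$ on $\mathrm P^1(\Q_p)$ with central character $\delta$, whose space of global sections $\SX$ has the following properties.
\begin{enumerate}
\item[(i)] The sections supported in $\Z_p$ form $D$, and $h,g_2,\alpha$ act on them as $1+T,\gamma,\varphi$. The space $\SX$ has a $G$-invariant Banach norm and a coarser Hausdorff topology, called weak. For $U$ compact open, the projector $\Res_U$ has norm $\le1$ and is weakly continuous.
\item[(ii)] There is an exact sequence of Banach spaces with $G$-action
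\[
0\longrightarrow M\longrightarrow\SX\longrightarrow\Pi\longrightarrow0 .
\]
Here $\Pi$ is admissible, topologically irreducible and infinite dimensional. With its weak topology, $M$ is the weak dual of $\Pi\otimes(\delta^{-1}\circ\det)$. In particular the unit ball $M^\circ$ is weakly compact and finitely generated over $\OO[[K]]$.
\item[(iii)] For small $r>0$ we have $\Res_{\Z_p}M\subset D^{(0,r]}$. The image of $D^\dagger$ in $\Pi$ consists of locally analytic vectors.
\item[(iv)] $\bigcap_n\varphi^n(D)=0$.
\end{enumerate}
\end{thm}

Fix $r$ as in (iii), and let $\SD$ be the Banach space $D^{(0,r]}$. We write $\bar x$ for the image in $\Pi$ of $x\in\SX$.

\begin{lem}\label{lem:facts}
\begin{enumerate}
\item[(i)] $M$ has no nonzero finite dimensional $K$-stable subspace.
\item[(ii)] If $x\in\SX$ and $\Res_{p^{-j}\Z_p}x=0$ for all $j\ge0$, then $x=0$.
\item[(iii)] The map $\Res_{\Z_p}:M\to\SD$ is bounded. There are a constant $C$ and positive numbers $\eta_n\to0$ such that $\|b^j\alpha^{-n}\bar y\|\le C\eta_n^j\|y\|_\SD$ for all $j,n\ge0$ and $y\in\SD$.
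\end{enumerate}
\end{lem}
\begin{proof}
(i) The sum of all such subspaces is finite dimensional, as $M$ is noetherian. It is stable under $G$, as the conjugates of $K$ are commensurable with $K$. By Theorem \ref{thm:colmez}(ii) it is zero.

(ii) The section $\mat0110x$ is supported in $p^n\Z_p$ for every $n$, so it lies in $\bigcap_n\varphi^n(D)$.

(iii) The first claim follows from the closed graph theorem. By Theorem \ref{thm:colmez}(iii), $\SD$ is the union over $N\geq2$ of the closed $\OO$-submodules
\[
\{y:\|b^j\bar y\|\le N(1-1/N)^j\text{ for all }j\}.
\]
By Baire's theorem one of them is open. So $\|b^j\bar y\|\le C\tau^j\|y\|_\SD$ for some $C$ and some $\tau<1$. Now $\alpha$ is an isometry and $\alpha^nb\alpha^{-n}=(1+b)^{p^n}-1$. We take for $\eta_n$ the Gauss norm of radius $\tau$ of this polynomial in $b$.
\end{proof}

\subsection{Analytic vectors of a given radius}

Let $\Lambda^\circ=\OO[[K]]$ and $\Lambda=\Lambda^\circ[1/p]$. For a real number $\sigma=p^{-s}$ with $0<s<1$, put
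\[
w_s\Big(\sum a_{\mathbf n}b^{\mathbf n}\Big)=\min_{\mathbf n}\big(v(a_{\mathbf n})+s|\mathbf n|\big),\qquad\|\cdot\|_\sigma=p^{-w_s}.
\]
We use the following facts from \cite[\S4]{ST}. The function $w_s$ is a valuation on $\Lambda$, and
\[
\gr_s\Lambda^\circ=\mathcal P:=k[\epsilon,X_1,\dots,X_4],
\]
where $\epsilon$ and $X_i$ are the symbols of $\varpi$ and $b_i$. For rational $\sigma$, the completion $\Lambda_\sigma$ of $\Lambda$ is a noetherian Banach algebra which is flat over $\Lambda$. (For irrational $s$, the valuation property follows by continuity in $s$. The graded ring is commutative because commutators in $K$ are $p$-th powers, so that $w_s(b_ib_j-b_jb_i)\ge\min(1+s,ps)>2s$.)

The filtration of $\Lambda^\circ$ defined by $w_s$ is obtained by giving $\varpi$ the weight $v(\varpi)$ and the augmentation ideal the weight $s$. So it is invariant under automorphisms of $K$ and under $g\mapsto g^{-1}$. It has finitely many jumps below any bound.

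Fix a presentation $M^\circ=(\Lambda^\circ)^m/J$. Give $M^\circ$ the quotient filtration, which is stable under $\GL_2(\Z_p)$. Let $M_\sigma$ be the separated completion of $M$ for the quotient seminorm from $\Lambda^m$. If $\sigma$ is rational, then $M_\sigma=\Lambda_\sigma\otimes_\Lambda M$. Define
\[
\overline M_\sigma=\gr_sM^\circ/(\epsilon-1),\qquad S_\sigma=\text{the support of $\overline M_\sigma$ in $\bar k^4$}.
\]
If $\sigma=|c|$ for a power $c$ of $\varpi$, then $\overline M_\sigma$ is the reduction modulo $\varpi$ of the unit ball $M_\sigma^\circ$ of $M_\sigma$, and $X_i$ acts as $b_i/c$.

The map sending $g$ to the class of $g-1$ in degree $s$ is a homomorphism. It identifies $K/K^p=M_2(\F_p)$ with the $\F_p$-span of the $X_i$. By the trace pairing we may thus view $S_\sigma$ as a Zariski closed subset of $M_2(\bar k)$, with
\begin{equation}\label{eq:coord}
X_1(\xi)=\xi_{21},\qquad X_2(\xi)=\xi_{11},\qquad X_4(\xi)=\mathrm{tr}\,\xi .
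\end{equation}
This subset is stable under conjugation by $\GL_2(\F_p)$.

\begin{lem}\label{lem:dual}
The space $\Pi_\sigma$ is the continuous dual of $M_\sigma$. It is nonzero if and only if $S_\sigma\ne\emptyset$. The set of $\sigma$ for which $S_\sigma=\emptyset$ is open.
\end{lem}
\begin{proof}
Twisting $\Pi$ by $\delta^{-1}\circ\det$ amounts to composing with the automorphism $g\mapsto g/\det g$ of $K$, so it does not change $\Pi_\sigma$. A vector $v$ lies in $\Pi_\sigma$ if and only if $\|av\|\le C\|a\|_\sigma$ for some $C$ and all $a\in\Lambda$. This says that the corresponding functional on $M$ is bounded for the quotient seminorm. Conversely, a functional bounded for this seminorm is continuous on the compact module $M^\circ$, so it comes from $\Pi$. This proves the first claim.

The set $S_\sigma$ is empty exactly when $\gr_sM^\circ$ is $\epsilon$-torsion. If the symbol of $z\in M^\circ$ is not $\epsilon$-torsion, then $z$ has nonzero seminorm, so $\Pi_\sigma\ne0$ by the Hahn--Banach theorem. If $\gr_sM^\circ$ is $\epsilon$-torsion, the generators $z_i$ satisfy relations $\varpi^jz_i=\sum_la_{il}z_l$ with $w_s(a_{il})>jv(\varpi)$. These force the seminorm to vanish, and the inequalities persist for nearby $s$.
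\end{proof}

\section{The supports $S_\sigma$}

\subsection{Variation of the radius}

\begin{prop}\label{prop:origin}
If $0\in S_\sigma$, then $S_{\sigma'}\neq\emptyset$ for some $\sigma'<\sigma$.
\end{prop}
\begin{proof}
The proof is a form of Buchberger's criterion. For nonzero $x\in(\Lambda^\circ)^m$, let $\ini_sx\in\mathcal P^m$ be its symbol, and let $\ini^+x$ be the part of $\ini_sx$ of lowest degree in the $X_i$. Then $\ini^+x$ is the symbol for the lexicographic valuation $w^+(x)=(w_s(x),\deg_X\ini^+x)$. The graded ring of $w^+$ is $\mathcal P$, bigraded by the degrees in $\epsilon$ and in $X$, and $w^+$ takes finitely many values below any bound. For fixed $x$, we have $\ini_{s'}x=\ini^+x$ whenever $s'>s$ is close enough to $s$.

Choose $x_1,\dots,x_e\in J$ whose symbols generate $\ini^+J$. Let $d:(\Lambda^\circ)^e\to J$ send the $j$-th basis vector to $x_j$, and give this basis vector the valuation of $x_j$. By successive approximation, every $x\in J$ is of the form $d(a)$ with $w^+(a)=w^+(x)$. It follows that every bihomogeneous relation among the $\ini^+x_j$ is the symbol of an element of $\ker d$. Choose finitely many $a_l\in\ker d$ whose symbols generate all the relations. Take $s'\in(s,1)$ so close to $s$ that $\ini_{s'}$ and $\ini^+$ agree on all the $x_j$ and $a_l$.

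Let $x\in J$ be nonzero. Choose $a\in d^{-1}(x)$ with $w_{s'}(a)$ maximal, which is possible because $w_{s'}(a)\le w_{s'}(x)$. If this inequality were strict, $\ini_{s'}a$ would be a relation. Subtracting a combination of the $a_l$ would then increase $w_{s'}(a)$. So equality holds, and $\ini_{s'}x$ is a combination of the $\ini^+x_j$. Hence $\ini_{s'}J=\ini^+J$.

The modules $\ini^+J$ and $\ini_sJ$ have the same image in $(\mathcal P/(X_1,\dots,X_4))^m$. Therefore $0\in S_{\sigma'}$ for $\sigma'=p^{-s'}$.
\end{proof}

\begin{cor}\label{cor:critical}
If $\rho=\rho(\Pi)>1/p$, then $\rho$ is rational, $S_\rho\ne\emptyset$ and $0\notin S_\rho$.
\end{cor}
\begin{proof}
Lemma \ref{lem:dual} gives $S_\rho\neq\emptyset$, and Proposition \ref{prop:origin} gives $0\notin S_\rho$. If $\rho$ were irrational, every homogeneous element of $\mathcal P$ would be homogeneous in the $X_i$. Then $S_\rho$ would be a nonempty closed cone, and would contain $0$.
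\end{proof}

\subsection{A consequence of Poincar\'e duality}

\begin{prop}\label{prop:infinite}
If $\sigma$ is rational, then $M_\sigma$ is zero or infinite dimensional. If $\sigma\in|L^\times|$, then $S_\sigma$ is empty or infinite.
\end{prop}
\begin{proof}
Suppose that $W=M_\sigma$ is finite dimensional. Its dual $W^*$ is a right $\Lambda_\sigma$-module. The group $K$ is an orientable Poincar\'e duality group of dimension $4$ \cite{La}. So $W$ is a perfect $\Lambda$-module with $R\Hom_\Lambda(W,\Lambda)=W^*[-4]$, and for every $\Lambda$-module $N$ we get
\[
\Hom_\Lambda(W,N)=\Tor_4^\Lambda(W^*,N)=\Tor_4^{\Lambda_\sigma}(W^*,\Lambda_\sigma\otimes_\Lambda N),
\]
using flatness for the second equality.

The map $W\to\Lambda_\sigma\otimes_\Lambda W$ is split by the action of $\Lambda_\sigma$. Its image is a dense finite dimensional subspace of a Banach space, so it is an isomorphism. Thus $N=M$ and $N=W$ give the same right hand side, and $\Hom_\Lambda(W,M)\cong\Hom_\Lambda(W,W)$. By Lemma \ref{lem:facts}(i), $W=0$.

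If $\sigma\in|L^\times|$ and $S_\sigma$ is finite, then $\overline M_\sigma$ is finite dimensional, hence so is $M_\sigma$. This gives the second claim.
\end{proof}

\section{Determination of the radius of analyticity}

\subsection{Restriction to a circle}

In this subsection $\sigma=|c|\in(1/p,1)$, where $c$ is a power of $\varpi$, and $\sigma_n=\sigma^{1/p^n}$. We make $M_\sigma$ a Banach module over $L\langle T/c\rangle$ by letting $T$ act as $b$, and we put
\[
Y=B_\sigma\widehat\otimes_{L\langle T/c\rangle}M_\sigma,\qquad Y'=F_\sigma\widehat\otimes_{L\langle T/c\rangle}M_\sigma .
\]
More precisely, the unit balls of $Y$ and $Y'$ are the $\varpi$-adic completions of the tensor products of unit balls. Modulo $\varpi^j$ they are localizations of $M_\sigma^\circ/\varpi^j$. So they are torsion free, and their reductions modulo $\varpi$ are
\begin{equation}\label{eq:red}
\overline M_\sigma[1/X_1]\qquad\text{and}\qquad k(X_1)\otimes_{k[X_1]}\overline M_\sigma .
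\end{equation}

The element $h$ commutes with $b$, and $h^p=1+b$. So $Y$ is a $B_{\sigma_1}$-module on which $1+T$ acts as $h$ and $\varphi(T)$ acts as $b$. Likewise $Y'$ is an $F_{\sigma_1}$-vector space. The element $\gamma$ acts semilinearly on both. Since $\mu(\sigma)<\sigma$, we have $\|\gamma-1\|\le\sigma$ on both, and $(\gamma-1)/c$ reduces to $X_2$.

Let $\pi:M\to Y$ be the natural map. It is bounded and commutes with $h$ and $\gamma$. It is also continuous on bounded sets for the weak topology, because the weak topology of $M^\circ$ is the adic topology for the maximal ideal of $\Lambda^\circ$.

\begin{prop}\label{prop:circle}
Suppose that $\rho(\Delta)<\sigma_1$. Then the images of the bounded, $B_{\sigma_1}$-linear, $\gamma$-equivariant maps $E_\sigma\to Y$ span a dense subspace of $Y$.
\end{prop}
\begin{proof}
Throughout, $n$ is large. In particular $\eta_n<\sigma$, and a fixed basis $e_1,e_2$ of $\SD$ is a basis of $\Delta_{\sigma_{n+1}}$.

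\emph{Step 1: maps $\kappa_n:\SD\to Y$.} Let $y\in\SD$. By Lemma \ref{lem:facts}(iii), after enlarging $C$, there are $m_j\in M$ with $m_0=0$ and
\[
\|b^j\alpha^{-n}y-m_j\|\le C\eta_n^j\|y\|_\SD .
\]
Then $\|m_{j+1}-bm_j\|\le C\eta_n^j\|y\|_\SD$. As $\|b^{-1}\|\le\sigma^{-1}$ on $Y$, the limit $\kappa_n(y)=\lim_jb^{-j}\pi(m_j)$ exists and does not depend on the choice of the $m_j$. For some $C'$ independent of $n$ and $j$,
\begin{equation}\label{eq:error}
\|\kappa_n(y)-b^{-j}\pi(m_j)\|\le C'(\eta_n/\sigma)^j\|y\|_\SD .
\end{equation}
So $\kappa_n$ is linear and bounded. We claim that
\begin{equation}\label{eq:equiv}
\kappa_n((1+T)^{p^n}y)=h\,\kappa_n(y),\qquad\kappa_n(\gamma^{-1} y)=\gamma^{-1}\kappa_n(y).
\end{equation}
For the first identity, use the approximations $hm_j$. For the second, write $\gamma b\gamma^{-1}=ub$ with $u\in\Z[b]$. Then $b^j\gamma^{-1}=\gamma^{-1}u^jb^j$, and we use the approximations $\gamma^{-1}u^jm_j$.

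\emph{Step 2: $\kappa_n$ extends to $\Delta_{\sigma_{n+1}}$.} Through $\varphi^{n+1}$, the module $\Delta_{\sigma_{n+1}}$ is free over $B_\sigma$ with basis $(1+T)^ie_l$, where $0\le i<p^{n+1}$. Let $\kappa'$ be the $B_\sigma$-linear map to $Y$ that agrees with $\kappa_n$ on this basis.

The difference $d=\kappa_n-\kappa'$ is bounded on $\SD$. It satisfies $d(qy)=b\,d(y)$ for $q=\varphi^{n+1}(T)$, so it kills $L[T]e_l$. Weierstrass division by $q^j$ shows that it kills $\OO[[T]]e_l$, because $\|b^j\|\to0$ on $Y$. Since $T$ divides $q$ and $b$ is invertible on $Y$, it kills $T^{-j}\OO[[T]]e_l$ for all $j$. These elements span a dense subspace of $\SD$, so $d=0$. We write $\kappa_n$ for $\kappa'$. It satisfies \eqref{eq:equiv}, because $\SD$ is dense in $\Delta_{\sigma_{n+1}}$.

\emph{Step 3: density.} Let $z\in M$, and put $y_n=\Res_{\Z_p}\alpha^nz$. The $y_n$ are bounded in $\SD$, because $\alpha$ is an isometry, and $\alpha^{-n}y_n=\Res_{p^{-n}\Z_p}z$. Let $z_n\in M$ be the element $m_1$ of Step 1 attached to $y_n$. Then
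\[
\|z_n-\Res_{p^{-n}\Z_p}bz\|\to0,\qquad\|\kappa_n(y_n)-b^{-1}\pi(z_n)\|\to0,
\]
the second by \eqref{eq:error}. The sequence $(z_n)$ is bounded, so it lies in a weakly compact set. Any weak limit point has the same restriction as $bz$ to every $p^{-j}\Z_p$, and so equals $bz$ by Lemma \ref{lem:facts}(ii). Thus $z_n\to bz$ weakly, and $\kappa_n(y_n)\to\pi(z)$. The images of the $\kappa_n$ are $B_\sigma$-submodules, and $\pi(M)$ generates a dense $B_\sigma$-submodule. Hence these images span a dense subspace of $Y$.

\emph{Step 4: reduction to $E_\sigma$.} Iterating \eqref{eq:dec} gives
\[
\Delta_{\sigma_{n+1}}=\varphi^n(E_\sigma)\oplus\bigoplus_{m=1}^n\bigoplus_{i=1}^{p-1}\varphi^{n-m}\big((1+T)^i\varphi(\Delta_{\sigma_m})\big).
\]
On the summand indexed by $(m,i)$, Lemma \ref{lem:theta}(ii) gives $\spr((\gamma-1)^{-1})\le\sigma_m^{-1}<\sigma^{-1}$. For $x$ in this summand,
\[
\|\kappa_n(x)\|=\|(\gamma-1)^j\kappa_n((\gamma-1)^{-j}x)\|\le\sigma^j\|\kappa_n\|\,\|(\gamma-1)^{-j}x\|\longrightarrow0 .
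\]
So $\kappa_n$ has the same image as $\kappa_n\varphi^n:E_\sigma\to Y$. By \eqref{eq:equiv}, this map is $B_{\sigma_1}$-linear and $\gamma$-equivariant.
\end{proof}

\subsection{Proof of the main theorem}

Enlarging $L$ changes neither $\rho(\Pi)$ nor $\rho(\Delta)$, nor any spectral radius. When a rational $\sigma$ is given, we may therefore assume that $\sigma\in|L^\times|$.

\begin{prop}\label{prop:le}
$\rho(\Pi)\le\rho(\Delta)$.
\end{prop}
\begin{proof}
Suppose that $\sigma=\rho(\Pi)>\rho(\Delta)$. By Corollary \ref{cor:critical}, $\sigma$ is rational, and we assume $\sigma\in|L^\times|$. By that corollary and Proposition \ref{prop:infinite}, the set $S=S_\sigma$ is infinite and does not contain $0$.

By Lemma \ref{lem:unique}, $\bigwedge^2\Delta_\sigma=B_\sigma(\nu)$. As $\lambda(\Delta_\sigma)<\sigma$, Lemma \ref{lem:norm} gives $|\nu(1+p)-1|<\sigma$. By \eqref{eq:central}, $b_4$ acts on $M$ by a scalar of absolute value less than $\sigma$. So every $\xi\in S$ has trace $0$.

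The operator $\theta=b^{-1}(\gamma-1)$ has norm $\le1$ on $Y$ and reduces to $X_2/X_1$. The vectors $y\in Y$ with $(\theta^p-\theta)^jy\to0$ form a closed subspace. By Lemma \ref{lem:theta}(i) and Proposition \ref{prop:circle}, this subspace is $Y$. Hence $(X_2/X_1)^p-X_2/X_1$ is locally nilpotent on $\overline M_\sigma[1/X_1]$. By \eqref{eq:coord}, each $\xi\in S$ satisfies $\xi_{21}=0$ or $\xi_{11}/\xi_{21}\in\F_p$. In both cases the first column of $\xi$ is a scalar multiple of a vector in $\F_p^2$. Since $S$ is stable under $\GL_2(\F_p)$, the same is true of $\xi x$ for every $x\in\F_p^2$.

Write the columns of $\xi$ as $a_1u_1$ and $a_2u_2$, with $a_i\in\bar k$ and $u_i\in\F_p^2\setminus\{0\}$. Suppose that $a_1,a_2$ are linearly independent over $\F_p$. The vector $a_1u_1+a_2u_2$ is a multiple of some nonzero $u\in\F_p^2$. Taking the exterior product with $u$ shows that $u_1,u_2\in\F_pu$. Then $\mathrm{tr}\,\xi$ is a nontrivial $\F_p$-linear combination of $a_1$ and $a_2$, contradicting $\mathrm{tr}\,\xi=0$.

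So every $\xi\in S$ is a scalar multiple of an element of $M_2(\F_p)$, and $S$ lies in a finite union of lines through $0$. Being infinite and Zariski closed, it contains one of these lines. This contradicts $0\notin S$.
\end{proof}

\begin{prop}\label{prop:ge}
$\rho(\Delta)\le\rho(\Pi)$.
\end{prop}
\begin{proof}
Suppose that $\rho=\rho(\Delta)>\rho(\Pi)$, and choose $\rho'\ge\rho(\Pi)$ satisfying \eqref{eq:rho'}. Let $\sigma\in(\rho',1)$ be rational, and put $W=F_\sigma\otimes E_\sigma$. By Proposition \ref{prop:criterion}, we obtain a contradiction once we show that $\lambda(W)\le\sigma$. We assume $\sigma\in|L^\times|$.

Since $\sigma>\rho(\Pi)$, we have $M_\sigma\neq0$, and $S_\sigma$ is infinite. The scalar by which $b_4$ acts has absolute value at most $\sigma$, so $|\nu(1+p)-1|\le\sigma$ and $X_4$ is constant on $S_\sigma$. As $p$ is odd, $X_4$ and the $\GL_2(\F_p)$-conjugates of $X_1$ span all linear forms. Hence $X_1$ takes infinitely many values on $S_\sigma$, and $Y'\neq0$ by \eqref{eq:red}. The natural map $Y\to Y'$ is then nonzero. Proposition \ref{prop:circle} therefore gives a nonzero $F_{\sigma_1}$-linear $\gamma$-equivariant map $W\to Y'$.

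Let $Q$ be its image. It is a finite dimensional $F_\sigma$-subspace of $Y'$, so $\lambda(Q)\le\sigma$. If the map is injective, we are done. Otherwise, $W$ has dimension $2$ and $Q$ has dimension $1$ over $F_{\sigma_1}$. The exterior product then gives an exact sequence
\[
0\longrightarrow\Hom_{F_{\sigma_1}}(Q,F_{\sigma_1}(\nu))\longrightarrow W\longrightarrow Q\longrightarrow0 .
\]
Regard the terms as $\gamma$-modules over $F_\sigma$. Lemma \ref{lem:theta}, applied to $\SR(\nu)$, gives $\lambda(F_{\sigma_1}(\nu))\le\sigma$. The left term is a submodule of $\Hom_{F_\sigma}(Q,F_{\sigma_1}(\nu))$. So $\lambda(W)\le\sigma$ by Lemma \ref{lem:norm}(iii).
\end{proof}

\begin{thm}\label{thm:main}
We have $\rho(\Pi)=\rho(\Delta)\in p^\Q$. For $\sigma\in(1/p,1)$, the space $\Pi_\sigma$ is zero if $\sigma<\rho(\Delta)$ and infinite dimensional otherwise.
\end{thm}
\begin{proof}
The equality follows from Propositions \ref{prop:le} and \ref{prop:ge}, and the rationality from Corollary \ref{cor:critical}. If $\sigma\ge\rho(\Pi)$, the same corollary shows that $\Pi_{\sigma'}\ne0$ for some rational $\sigma'\in(1/p,\sigma]$. This subspace of $\Pi_\sigma$ is infinite dimensional by Lemma \ref{lem:dual} and Proposition \ref{prop:infinite}.
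\end{proof}

\section{Trianguline and de Rham representations}

\subsection{Trianguline representations}

\begin{prop}\label{prop:tri}
If $\Delta$ is an extension of $\SR(\delta_2)$ by $\SR(\delta_1)$, then
\[
\rho(\Pi)=\max\big(1/p,\ |\delta_1(1+p)-1|,\ |\delta_2(1+p)-1|\big).
\]
\end{prop}
\begin{proof}
Let $\rho_0$ be the right hand side, and let $\rho=\rho(\Delta)=\rho(\Pi)$. By Lemma \ref{lem:unique}, $F_\sigma\otimes\Delta_\sigma$ is an extension of $F_\sigma(\delta_2)$ by $F_\sigma(\delta_1)$ for every rational $\sigma>\rho$. Hence $|\delta_i(1+p)-1|<\sigma$, and $\rho_0\le\rho$.

If $\rho_0<\rho$, choose $\rho'\ge\rho_0$ satisfying \eqref{eq:rho'}. For rational $\sigma>\rho'$, the module $F_\sigma\otimes E_\sigma$ is an extension of $F_{\sigma^{1/p}}(\delta_2)$ by $F_{\sigma^{1/p}}(\delta_1)$. Both have $\lambda\le\sigma$ by Lemma \ref{lem:theta}. This contradicts Proposition \ref{prop:criterion}.
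\end{proof}

\subsection{De Rham representations}

Let $V$ be de Rham, with Weil--Deligne representation $\WD(V)$. Let $r$ be the least number $\ge0$ such that the ramification group $G_{\Q_p}^u$ acts trivially on $\WD(V)$ for all $u>r$. Let $H=G_{\Q_p(\mu_{p^\infty})}$. The field of norms identifies $H$ with the Galois group of $\F_p((T))$, and $H^{\Psi(u)}=H\cap G_{\Q_p}^u$ \cite[\S3.3]{Wi}. Let $\beta\ge0$ be the highest break of $\WD(V)$ for the filtration of $H$.

Put $\nabla=\log\gamma/\log(1+p)$ and $\partial=t^{-1}\nabla$, so that $\partial=(1+T)\,d/dT$ on functions. Berger \cite{Be02,Be08} attaches to $V$ a $(\varphi,\Gamma)$-module $N$ over $\SR$ with $N[1/t]=\Delta[1/t]$ and $\partial N\subset N$. One recovers $\WD(V)$ functorially from $N$, and the local monodromy of the differential module $N$ is given by the action of the inertia subgroup of $H$ on $\WD(V)$. The formula $\partial=p^{-1}\psi\partial\varphi$ shows that $\partial$ preserves every model of $N$.

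The generic radius of convergence of a model of $N$ at $\sigma$ is
\[
R(\sigma)=\liminf_j\Big\|\binom\partial j\Big\|^{-1/j},
\]
where the operator norms are taken on $F_\sigma\otimes N_\sigma$. By the theorem of Matsuda, Tsuzuki and Crew (see \cite[\S5]{Ke}),
\begin{equation}\label{eq:MTC}
R(\sigma)=\sigma^{1+\beta}\quad\text{for $\sigma$ close to $1$.}
\end{equation}
The next lemma is standard in the theory of Frobenius antecedents \cite{ChD}. We include the proof for our choice of $\varphi$.

\begin{lem}\label{lem:R}
\begin{enumerate}
\item[(i)] If $\spr(\partial|F_\sigma\otimes N_\sigma)<p$, then $R(\sigma)>\omega^p$ and $R(\sigma^{1/p})=R(\sigma)^{1/p}$.
\item[(ii)] If $R(\sigma)>\omega$, then $\spr(\partial^p-\partial|N_\sigma)<1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The inequality follows from $|j!|\ge\omega^j$ and $\omega^p=\omega/p$. The number $R(\sigma)$ is the radius of the largest disc about a generic point, of radius at most $\sigma$, on which all horizontal sections converge. For $R'>\omega$, the map $\varphi$ makes a generic disc of radius $R'$ a $\mu_p$-covering of a generic disc of radius $R'^p$. Pulling back solutions gives $R(\sigma^{1/p})\ge R(\sigma)^{1/p}$. The pulled back solutions are $\mu_p$-invariant, and remain so on any larger disc where they converge. So they descend, which gives equality.

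(ii) The operators $\partial(\partial-1)\cdots(\partial-j+1)$ tend to $0$ in norm. They span $\Z_p[\partial]$, so there is an equivalent norm with $\|\partial\|\le1$. Now use the congruence $X(X-1)\cdots(X-pj+1)\equiv(X^p-X)^j \pmod p$ with $j$ large.
\end{proof}

\begin{prop}\label{prop:N}
If $\WD(V)$ is absolutely irreducible, then
\[
\rho(\Delta)=\max\big(1/p,\ |\nu(1+p)-1|,\ \omega^{p/(1+\beta)}\big).
\]
\end{prop}
\begin{proof}
Let $\rho_0$ be the right hand side. For large $a$ we have $t^aN\subset\Delta$. By Lemma \ref{lem:unique}, the $\gamma$-modules $F_\sigma\otimes E_\sigma$ attached to $\Delta$ and to $N$ are therefore isomorphic whenever both are defined. Lemma \ref{lem:theta} and Proposition \ref{prop:criterion} show that neither of $\rho(\Delta)$, $\rho(N)$ can be smaller than the other. We work with $N$ from now on, and put $\rho=\rho(N)$. The character of $\det N$ differs from $\nu$ by a character $x\mapsto x^j$ with $j\in\Z$. This does not affect $\rho_0$, so we call it $\nu$ again.

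\emph{The inequality $\rho\ge\rho_0$.} Let $\sigma>\rho$ be rational. Taking determinants gives $|\nu(1+p)-1|<\sigma$. Choose a norm on $F_\sigma\otimes N_\sigma$ as in Lemma \ref{lem:norm}(i), with $\|\gamma-1\|\le\lambda<\sigma$. Then $\|\log\gamma\|\le|t|_\lambda<|t|_\sigma$, so
\begin{equation}\label{eq:partial}
\spr(\partial|F_\sigma\otimes N_\sigma)<p .
\end{equation}
Lemma \ref{lem:R}(i) and \eqref{eq:MTC} give $R(\sigma)=\sigma^{1+\beta}>\omega^p$ for all rational $\sigma>\rho$. Hence $\rho\ge\rho_0$.

\emph{The inequality $\rho\le\rho_0$.} Suppose that $\rho>\rho_0$, and choose $\rho'\ge\rho_0$ satisfying \eqref{eq:rho'}. For rational $\sigma>\rho'$ we have $R(\sigma^{1/p})=\sigma^{(1+\beta)/p}>\omega$. So $\spr(\partial^p-\partial|E_\sigma)<1$ by Lemma \ref{lem:R}(ii). Moreover
\[
\partial\big((1+T)^i\varphi(x)\big)=(1+T)^i\varphi\big((i+p\partial)x\big).
\]
In view of \eqref{eq:partial}, Lemma \ref{lem:extend} applies with $u=\partial$. Thus $N$ has a model of radius $\rho'$, and $\spr(\partial|N_\sigma)<p$ for all rational $\sigma>\rho'$.

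Fix such a $\sigma$, and let $I=[\sigma,\sigma^{1/p}]$. The identity $\nabla(\nabla-1)\cdots(\nabla-j+1)=t^j\partial^j$ gives
\[
\spr(\nabla|N_\tau)\le\max\big(1,|t|_\tau\,\spr(\partial|N_\tau)\big).
\]
We have $|t|_{\sigma^{1/p}}=p|t|_\sigma>1$ and $\spr(\partial|N_{\sigma^{1/p}})\le1$. So the right hand side is at most $p|t|_\sigma$ at both endpoints of $I$, and $\spr(\log\gamma|N_I)\le|t|_\sigma$.

Inside the open disc $|x-1|<1$, the locus $|\log x|\le|t|_\sigma$ is the union of the discs $|x-\zeta|\le\sigma$ for $\zeta\in\mu_{p^\infty}$. The Berkovich spectrum of $\gamma$ on $N_I$ is compact and lies in this locus, so it meets finitely many of these discs. Choose a centre $\zeta$ for each, and enlarge $L$ to contain them. Holomorphic functional calculus \cite[Ch.~7]{Bk} gives
\[
N_I=\bigoplus_\zeta N_I^\zeta,\qquad N_I^\zeta=\Big\{x:\limsup_j\|(\gamma-\zeta)^jx\|^{1/j}\le\sigma\Big\}.
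\]
By Lemmas \ref{lem:convex} and \ref{lem:theta}, $\spr(\gamma-1|B_I)\le\sigma$. So \eqref{eq:leibniz}, applied to $\zeta^{-1}\gamma$, shows that the $N_I^\zeta$ are $B_I$-submodules. It also shows that their restrictions to the two boundary circles are described by the same growth condition. Hence $\varphi(N_\sigma^\zeta)\subset N_{\sigma^{1/p}}^\zeta$. The summands are stable under $\Gamma$, and their pullbacks by the powers of $\varphi$ glue to a decomposition of the $(\varphi,\Gamma)$-module $N$.

Since $\WD(V)$ is absolutely irreducible, only one $\zeta$ occurs. Taking determinants on $N_\sigma$ gives $|\nu(1+p)-\zeta^2|\le\sigma$. As $|\nu(1+p)-1|\le\sigma$ and $p$ is odd, we get $|\zeta-1|\le\sigma$. Thus $\lambda(E_\sigma)\le\sigma$ for every rational $\sigma>\rho'$, contradicting Proposition \ref{prop:criterion}.
\end{proof}

\begin{thm}\label{thm:dR}
If $V$ is de Rham, then $\rho(\Pi)=\max(1/p,f(r))$.
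\end{thm}
\begin{proof}
Note that $f(r)=\omega^{p/(1+\Psi(r))}$ is increasing in $r$. Let $\eta$ be the product of $x\mapsto x^j$, $j\in\Z$, with a smooth character of highest break $m$. The smooth factor sends $1+p$ to a root of unity of order $p^m$, so
\begin{equation}\label{eq:char}
\max(1/p,|\eta(1+p)-1|)=\max(1/p,f(m)).
\end{equation}
Suppose that $\WD(V)$ becomes reducible after enlarging $L$. Then $\Delta$ has a triangulation whose parameters are of this form, with the two characters of $\WD(V)$ as smooth factors \cite{Be08}. We conclude by Proposition \ref{prop:tri}.

Now suppose that $\WD(V)$ is absolutely irreducible. Write $\beta=\Psi(r')$, and let $r''$ be the highest break of $\det\WD(V)$. By Theorem \ref{thm:main}, Proposition \ref{prop:N} and \eqref{eq:char}, it suffices to show that $r=\max(r',r'')$. Clearly $r\ge\max(r',r'')$. Let $u>\max(r',r'')$. The commutators of $G_{\Q_p}$ with $G_{\Q_p}^u$ lie in $H\cap G_{\Q_p}^u$, which acts trivially. By Schur's lemma the pro-$p$ group $G_{\Q_p}^u$ acts by scalars. These have square $1$, so they are trivial.
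\end{proof}

\begin{example}\label{ex}
Suppose that $V$ has distinct Hodge--Tate weights and that $\WD(V)$ is absolutely irreducible with Swan conductor $1$. Then $r=1/2$, and
\[
\rho(\Pi)=p^{-2p/(p^2-1)}<\omega .
\]
For $\sigma<\omega$, the orbit map of a vector of $\Pi_\sigma$ is analytic on all of $K$. If the vector is locally algebraic, its orbit map is therefore algebraic on $K$. By the compatibility with the classical correspondence (see \cite{CDP}), the smooth factor of the locally algebraic vectors has depth $1/2$, so it has no nonzero $K$-fixed vector. Hence for $p^{-2p/(p^2-1)}\le\sigma<\omega$, the space $\Pi_\sigma$ is infinite dimensional and contains no nonzero locally algebraic vector.
\end{example}

\end{document}
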